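# Every quantization is a Berezin–Toeplitz quantization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Stone–von Neumann theorem for arbitrary symplectic manifolds. Suppose a family of operators multiplies like functions up to $O(\hbar)$ and satisfies Dirac's commutator rule up to $O(\hbar^2)$. Then, over every compact set, it is conjugate up to $O(\hbar)$ to the Berezin–Toeplitz quantization of a vector bundle, and this bundle is a complete invariant. On closed manifolds we deduce a Riemann–Roch formula for every quantization. We also settle a conjecture of Ioos, Kazhdan and Polterovich: it is false in general, and true in bounded multiplicity on every closed surface. Finally, we derive the prequantization condition from the operator axioms.

## 1. Introduction

Berezin–Toeplitz quantization compresses multiplication operators to a space of holomorphic, or nearly holomorphic, sections. It obeys the correspondence principle on closed prequantized manifolds [BG, BMS, MM]. Ioos, Lu, Ma and Marinescu [ILMM] prove the same on non-compact complex manifolds whose Kodaira Laplacian has a spectral gap; see also [HM]. We prove the converse: the correspondence principle forces the Berezin–Toeplitz construction.

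### 1.1. Previous results

Ioos, Kazhdan and Polterovich [IKP] posed the problem of classifying quantizations up to conjugation. The best result known to me is their Theorem 1.8. It concerns $S^2$ and $\mathbb T^2$ of area $2\pi$, with $\hbar=1/k$. If a quantization has a second-order product expansion and $\limsup \dim H_k/k<2$, then it is conjugate up to $O(\hbar)$ to a Berezin–Toeplitz quantization. Their proof uses the representation theory of $\mathfrak{su}(2)$ and of the quantum torus. They proposed the following.

**Conjecture** [IKP, §1.3]. *Two quantizations of a closed symplectic manifold whose Hilbert spaces have the same dimensions are conjugate up to $O(\hbar)$.*

Charles [Ch] had compared the Berezin–Toeplitz quantizations of different complex structures. Fedosov [Fe] obtained integrality conditions for all-order representations of star products, under assumptions on the trace. Hawkins [Ha] obtained such conditions on $S^2$ without a trace.

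### 1.2. Definitions

Let $(M,\omega)$ be a connected symplectic manifold of dimension $2n$, without boundary and not necessarily compact. Fix a compatible almost complex structure $J$. The metric $\omega(\cdot,J\cdot)$ need not be complete. Put $\xi_f=J\operatorname{grad}f$ and $\{f,g\}=df(\xi_g)$, so that $\omega(\cdot,\xi_f)=df$.

Fix a positive sequence $\hbar=\hbar_k\to0$ and put $\varepsilon=\sqrt\hbar$. We usually omit the index $k$. All statements are for large $k$, with a threshold that may depend on the compact sets involved. For operators, $O(\cdot)$ refers to the operator norm.

A **family** on $M$ is a sequence of separable Hilbert spaces $H$ and continuous linear maps $T:C_c^\infty(M)\to B(H)$ such that $T(\bar f)=T(f)^*$ and
$$T(f)=O(1),\qquad T(f)T(g)=T(fg)+O(\hbar).\tag{Q1}$$
If $M$ is closed we require $T(1)=1$. A family is a **quantization** if also
$$[T(f),T(g)]=i\hbar\,T(\{f,g\})+O(\hbar^2).\tag{Q2}$$
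By Banach–Steinhaus, such estimates are uniform on bounded subsets of $C_c^\infty(M)$. These axioms are weaker than those of [IKP] and than the "Berezin–Toeplitz package" of [ILMM].

Families $T,T'$ are **equivalent** if for each compact $K\subset M$ there are partial isometries $U:H\to H'$ such that, for all $f$ supported in $K$, the operators
$$UT(f)-T'(f)U,\qquad (1-U^*U)T(f),\qquad (1-UU^*)T'(f)$$
are $O(\hbar)$. If $M$ is closed, taking $f=1$ shows that $U$ is unitary. We then recover the semi-classical equivalence of [IKP].

An **almost prequantum bundle** is a sequence of Hermitian vector bundles $E$ with unitary connections $\nabla$ whose curvatures satisfy
$$R=-i\omega/\hbar+\beta,\qquad \beta=O(1)\text{ uniformly on compact sets}.$$
The rank may depend on $k$, and the fibres may be separable Hilbert spaces. Two such bundles are **boundedly isomorphic** if over each open $\Omega\Subset M$ there are unitary isomorphisms $\Phi$ with $\sup_\Omega\|\nabla\Phi\|=O(1)$.

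Write $\bar\partial=\nabla^{0,1}$ and $\|s\|_*=\|s\|+\|\bar\partial s\|$, with $L^2$ norms. A *test section* is a compactly supported $H^1$ section. Constants in estimates for test sections may depend on a compact set containing the support. Orthogonal projectors $P$ on $L^2(M,E)$ are **of Bergman type** if their ranges lie in $H^1_{\rm loc}$ and
$$\chi\bar\partial P=O(1)\quad(\chi\in C_c^\infty(M)),\qquad \|s-Ps\|\le C\varepsilon\|s\|_*\quad(s\text{ a test section}).$$
The corresponding **Toeplitz family** is $T^E(f)=PfP$ on $\operatorname{Ran}P$.

The Bergman projectors of [ILMM] are of this type, with $\hbar=1/p$, $\omega=iR^L$, and the volume form absorbed into the fibre metric. Indeed $\bar\partial P=0$, and the second estimate follows from their spectral gap. This includes the compact Kähler case.

### 1.3. New results

**Theorem A (classification).** *Let $(M,\omega)$ be any connected symplectic manifold.*

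1. *Every almost prequantum bundle $E$ has projectors of Bergman type. All the resulting Toeplitz families $T^E$ are equivalent, and one of them differs by $O(\hbar)$ from a quantization.*
2. *For every quantization $T$ and every connected open $\Omega\Subset M$, the restriction of $T$ to $C_c^\infty(\Omega)$ is equivalent to $T^E$ for some almost prequantum bundle $E\to\Omega$.*
3. *$T^E$ and $T^{E'}$ are equivalent if and only if $E$ and $E'$ are boundedly isomorphic. If the ranks are bounded, this holds if and only if, over each relatively compact open set, $E_k\cong E'_k$ as complex vector bundles for large $k$.*

For closed $M$ we take $\Omega=M$ and get a bijection between classes of quantizations and classes of almost prequantum bundles. We call $r_k=\operatorname{rank}E_k$ the **multiplicity** of $T$.

**Theorem B.** *Let $M$ be closed.*

1. *For every quantization, $\dim H_k$ is finite exactly when $r_k$ is, and then*
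$$\dim H_k=\int_M\operatorname{ch}(E_k)\operatorname{Td}(M)=r_k\,\frac{\operatorname{vol}M}{(2\pi\hbar)^n}\,(1+O(\hbar)).$$
2. *Classes of quantizations of multiplicity one correspond bijectively to sequences $c_k\in H^2(M;\mathbb Z)$, up to eventual equality, such that $c_k-[\omega]/2\pi\hbar_k$ is bounded in $H^2(M;\mathbb R)$.*
3. *Let $\hbar=1/k$ and let $L$ be a line bundle with curvature $-i\omega$. Every quantization with $\dim H_k=O(k^n)$ is equivalent to $T^{L^k\otimes F_k}$, where the $F_k$ come from a finite list of bundles.*

The axioms of [IKP] also imply that there are $C_1(f,g),C_2(f,g)\in C_c^\infty(M)$, independent of $k$, with $C_1(f,g)-C_1(g,f)=i\{f,g\}$ and
$$T(f)T(g)=T\big(fg+\hbar C_1(f,g)+\hbar^2C_2(f,g)\big)+o(\hbar^2).\tag{Q3}$$

**Theorem C (integrality).** *Let $\hbar=1/k$. If $M$ has a quantization $T$ of multiplicity one satisfying (Q3), then $\omega/2\pi$ has integer periods. So there is a line bundle $L$ with curvature $-i\omega$. If $M$ is closed, $T$ is equivalent to $T^{L^k\otimes F\otimes\tau_k}$ for a fixed line bundle $F$ and torsion line bundles $\tau_k$.*

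**Corollary D.**

1. *The conjecture holds on every closed surface when $\dim H_k=O(1/\hbar)$.*
2. *It holds in multiplicity one when $H^2(M;\mathbb Z)\cong\mathbb Z$, for example on $\mathbb{CP}^n$.*
3. *It fails in multiplicity one on $S^2\times S^2$, and in unbounded multiplicity on $S^2$.*
4. *If $M$ is an open surface or is diffeomorphic to $\mathbb R^{2n}$, it has exactly one quantization of multiplicity one, up to equivalence.*

We do not treat the finer classification modulo $\hbar^m$, $m\ge2$, which is also raised in [IKP].

**Method.** The fibre $E_x$ is the lowest spectral subspace of the quantized squared distance to $x$. This "displacement Hamiltonian" and its Berry connection come from the physics of matrix geometry [Is, IMM, St]. We correct that connection by the leading term of Fedosov's connection [Fe].

The main difficulty is to identify $H$ with a space of sections, since (Q1) and (Q2) give no rapid off-diagonal decay. We use the Weyl functional calculus [An] to embed $H$ isometrically in $L^2(\mathbb R^m;H)$. The annihilation equations of the image then become three conditions: concentration on $M$, taking values in $E$, and the Cauchy–Riemann equation.

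## 2. Comparing families

Let $(u_j)$ be a unitary frame of $T^{1,0}M$. Since $d\omega=0$, Stokes' theorem gives the standard identity $\nabla^*\nabla=2\bar\partial^*\bar\partial+\sum_jR(u_j,\bar u_j)$. On an almost prequantum bundle it reads
$$\Box:=2\hbar\,\bar\partial^*\bar\partial=\hbar\nabla^*\nabla-n+\hbar b,\tag{2.1}$$
where the endomorphism $b$ is locally $O(1)$. Hence test sections satisfy
$$\|\varepsilon\nabla s\|\le C(\|\varepsilon\bar\partial s\|+\|s\|).\tag{2.2}$$

**Lemma 2.1.** *Let $c>0$ and $b_j=\partial_j+2c\zeta_j$ on $\mathbb R^d_\zeta$. Let $\mu$ be $1$, $(1+|\zeta|^2)^{1/2}$ or $(1-\Delta)^{1/2}$. If $F$ takes values in a Hilbert space $\mathcal H$ and $F,\zeta F,\partial F\in L^2$, then*
$$\operatorname{dist}\big(F,\ e^{-c|\zeta|^2}\mathcal H\big)\le C\sum_j\|\mu^{-1}b_jF\|.$$

*Proof.* Let $N^{-1}$ be the inverse of the harmonic oscillator $N=\sum b_j^*b_j$ off its kernel, extended by zero. The projection of $F$ off the kernel is $\sum N^{-1}b_j^*b_jF$. The Hermite basis shows that $\mu b_jN^{-1}$ is bounded. So is its adjoint. ∎

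**Lemma 2.2.** *Two families are equivalent if, for each compact $K$, there is $S=O(1)$ such that for all $f$ supported in $K$,*
$$ST(f)-T'(f)S=O(\hbar),\quad (1-S^*S)T(f)=O(\varepsilon),\quad(1-SS^*)T'(f)=O(\varepsilon).$$
*In particular, equivalence is transitive.*

*Proof.* Given $K$, choose a cutoff $\chi=1$ on $K$, and take the operator $S$ belonging to $\operatorname{supp}\chi$. The operator $B=1-S^*S$ commutes with $T(\chi)$ up to $O(\hbar)$. For $f$ supported in $K$ we get
$$B^2T(f)=BT(\chi)\,BT(f)+O(\hbar)=O(\hbar).$$
The same argument applies to $1-SS^*$.

Put $h(t)=t^{-1/2}1_{t\ge1/2}$ and $U=Sh(S^*S)=h(SS^*)S$. This is a partial isometry. Both $|h(t)-(3-t)/2|$ and $1_{t<1/2}$ are at most $C(1-t)^2$. The first bound lets us replace $U$ by $S(3-S^*S)/2$ in $UT(f)-T'(f)U$, which is therefore $O(\hbar)$. The second gives the other two conditions. ∎

A **realization** of a family $T$ in $E$ is a sequence $V:H\to L^2(M,E)$, with $V=O(1)$ and range in $H^1_{\rm loc}$, such that for $f\in C_c^\infty(M)$ and test sections $s$:

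- (R1) $f\bar\partial V=O(1)$;
- (R2) $\|s-VV^*s\|\le C\varepsilon\|s\|_*$;
- (R3) $T(f)=V^*fV+O(\varepsilon)$;
- (R4) $\|(VT(f)-fV)^*s\|\le C\hbar\|s\|_*$.

Restricting a realization to an open subset gives a realization.

**Lemma 2.3.** *(a) If $P$ is of Bergman type, then $PfP$ is a family, and the inclusion of $\operatorname{Ran}P$ realizes it.*

*(b) Families realized in boundedly isomorphic bundles are equivalent.*

*Proof.* (a) Write $P^\perp=1-P$. The definition gives (R1)–(R3) and $P^\perp fP=O(\varepsilon)$. Hence $PfP^\perp gP=O(\hbar)$, which is (Q1). Also $\|P\bar fP^\perp s\|\le C\varepsilon\|P^\perp s\|\le C\hbar\|s\|_*$, which is (R4).

(b) Choose a real cutoff $\chi=1$ on $K$ and identify the bundles near its support. The two norms $\|\cdot\|_*$ are uniformly equivalent there. Put $S=V'^*\chi V$. For $f$ supported in $K$, (R1) and (R4) give
$$ST(f)=V'^*fV+O(\hbar)=T'(f)S+O(\hbar).$$
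Then (R1)–(R3) give
$$S^*ST(f)=V^*\chi V'V'^*fV+O(\hbar)=T(f)+O(\varepsilon).$$
The estimate for $SS^*$ is symmetric. Apply Lemma 2.2. ∎

## 3. Existence: proof of Theorem A(1)

Take the Friedrichs extension of $\Box$ and put $P=1_{[0,1]}(\Box)$. Its range consists of smooth sections, and $\|P^\perp s\|^2\le2\hbar\|\bar\partial s\|^2$ for test sections. We also use the Kostant–Souriau operators $\mathcal K_f=f-i\hbar\nabla_{\xi_f}$. The curvature formula gives
$$[\varepsilon\nabla_\eta,\varepsilon\nabla_\xi]=-i\omega(\eta,\xi)+\hbar\nabla_{[\eta,\xi]}+\hbar\beta(\eta,\xi),$$
$$[\nabla_\eta,\mathcal K_f]=-i\hbar\big(\nabla_{[\eta,\xi_f]}+\beta(\eta,\xi_f)\big),$$
$$[\mathcal K_f,\mathcal K_g]=i\hbar\mathcal K_{\{f,g\}}-\hbar^2\beta(\xi_f,\xi_g).\tag{3.1}$$

Call an operator *basic* if it is a fixed compactly supported function, or $\varepsilon\nabla_\eta$ for a fixed compactly supported vector field $\eta$. By (2.2), $A(\Box+2)^{-1/2}=O(1)$ for basic $A$. Let $\mathcal R$ denote any finite sum of terms $A_1^*bA_2$, with $A_1,A_2$ basic and $b=O(1)$ an endomorphism.

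Near a given compact set, write $\nabla^*\nabla=\sum\nabla_{\eta_j}^*\nabla_{\eta_j}$ with finitely many real, compactly supported $\eta_j$. Let $a=\varepsilon\nabla_\xi$, where $\xi$ is compactly supported and of type $(0,1)$. Then $2i\sum\omega(\eta_j,\xi)\eta_j=-2iJ\xi=-2\xi$. So (2.1) and the first two commutators give
$$[\Box,a]=-2a+\varepsilon\mathcal R,\qquad[\Box,\mathcal K_f]=\hbar\mathcal R.\tag{3.2}$$

We claim that for all $l\ge0$, all $\chi\in C_c^\infty(M)$ and all such $a$,
$$\chi\Box^lP=O(\varepsilon^l),\qquad a\Box^lP=O(\varepsilon^{l+1}).\tag{3.3}$$
The first estimate is trivial for $l=0$. Assume it for some $l$ and put $F=\Box^lP$. Then $\chi\Box F=\chi F\,\Box P=O(\varepsilon^l)$. For real $\chi$ we have
$$\langle\Box\chi s,\chi s\rangle=\operatorname{Re}\langle\chi\Box s,\chi s\rangle+2\hbar\big\||\bar\partial\chi|s\big\|^2.$$
With (2.2), this gives $AF=O(\varepsilon^l)$ for basic $A$. Hence $(\Box+2)^{-1/2}\mathcal RF=O(\varepsilon^l)$. By (3.2),
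$$(\Box+2)aF=aF\,\Box P+\varepsilon\mathcal RF.$$
Thus $\|aF\|\le\frac12\|aF\|+C\varepsilon^{l+1}$, which proves the second estimate. The same equation now gives $(\Box+2)^{1/2}aF=O(\varepsilon^{l+1})$. Locally $\Box$ is a sum of terms $2a^*a$, so the first estimate follows for $l+1$.

The case $l=0$ of (3.3) shows that $P$ is of Bergman type. Taking adjoints also gives $P\nabla_\xi P=O(1)$ for every compactly supported $\xi$. We obtain a weak form of Tuynman's relation:
$$P\mathcal K_fP=PfP+O(\hbar).\tag{3.4}$$

Put $B=P^\perp\mathcal K_fP$. On $\operatorname{Ran}P^\perp$ we have $\|\Box^{-1}\|\le1$, and (3.2) gives $B=\Box^{-1}B\Box+O(\hbar)$. Iterating once and using (3.3),
$$P^\perp\mathcal K_fP=\Box^{-2}P^\perp\mathcal K_f\Box^2P+O(\hbar)=O(\hbar).\tag{3.5}$$
The formal adjoint of $\mathcal K_f$ is $\mathcal K_{\bar f}$. So (3.1), (3.4) and (3.5) show that $P\mathcal K_fP$ is a quantization. Independence of $P$ follows from Lemma 2.3. ∎

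## 4. The bundle of coherent states

Fix a quantization $T$ and $\Omega\Subset M$. Extend $T$ to $\mathcal A=C_c^\infty(M)+\mathbb C$ by $T(1)=1$.

By Nash's theorem there is an isometric embedding $e:M\to\mathbb R^{m-1}$. Choose a real cutoff $\chi$ equal to $1$ on an open neighbourhood $\Omega'$ of $\overline\Omega$, and put $\phi=(\chi e,\chi)$. The map $\phi$ embeds $\Omega'$ isometrically in $\mathbb R^m$, and $\phi(\Omega')$ is disjoint from the compact set $\phi(M\setminus\Omega')$.

We identify $\Omega'$ with its image and extend $J$ by zero on normal vectors. For $u\in\mathbb C^m$ put $\phi_u=u\cdot\phi$, where the dot product is bilinear. On $\Omega'$ we have $\{\phi_u,\phi_w\}=u\cdot Jw$.

For $x\in\overline\Omega$ define
$$X_a=T(\phi_a),\qquad Y_a=\frac{X_a-x_a}{\varepsilon},\qquad Y_u=\sum_a u_aY_a,\qquad Q=\sum_aY_a^2.$$
Put $\|v\|_j=\|(1+Q)^{j/2}v\|$. We write $B=O_j(\delta)$ if $\|Bv\|\le C\delta\|v\|_j$ uniformly in $x$. Note that $\varepsilon Y_a=O(1)$.

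**Lemma 4.1.** *For $f\in\mathcal A$, bounded vectors $u,w$, and bounded $\nu$ normal at $x$:*
$$Y_u=O_1(1),\qquad Y_uY_w=O_2(1),\tag{4.1}$$
$$T(f)=f(x)+O_1(\varepsilon)=f(x)+\varepsilon Y_{\operatorname{grad}f}+O_2(\hbar),\qquad Y_\nu=O_2(\varepsilon),\tag{4.2}$$
$$[Y_u,Y_w]=iu\cdot Jw+O_1(\varepsilon)=iu\cdot Jw+i\varepsilon Y_{\operatorname{grad}\{\phi_u,\phi_w\}}+O_2(\hbar),\tag{4.3}$$
$$[Q,Y_u]=2iY_{Ju}+O_2(\varepsilon).\tag{4.4}$$

*Proof.* By (Q2), $[Y_u,Y_w]=iT(\{\phi_u,\phi_w\})+O(\hbar)$. Therefore $[Y_a,[Y_u,Y_w]]=O(\varepsilon)$ and
$$[Q,Y_u]=2\sum_a[Y_a,Y_u]Y_a+O(\varepsilon)=O_1(1).\tag{4.5}$$
This proves (4.1), because
$$\sum_{a,b}\|Y_aY_bv\|^2=\|Qv\|^2+\sum_b\langle[Q,Y_b]v,Y_bv\rangle.$$

Next, there are $f_{ab}$, lying in a bounded subset of $\mathcal A$ as $x$ varies, such that
$$f=f(x)+\operatorname{grad}f(x)\cdot(\phi-x)+\sum f_{ab}\,(\phi_a-x_a)(\phi_b-x_b).\tag{4.6}$$
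If $f$ is supported in $\Omega'$, extend it to $\mathbb R^m$ with zero normal derivative and use Taylor's formula. If $f$ vanishes near $\overline\Omega$, divide by $|\phi-x|^2$. Every $f$ is a sum of two such functions.

Applying (Q1) to (4.6) gives
$$T(f)=f(x)+\varepsilon Y_{\operatorname{grad}f}+\hbar\sum T(f_{ab})Y_aY_b+O(\hbar).$$
Both expansions in (4.2) follow, and the choice $f=\phi_\nu$ bounds $Y_\nu$. The choice $f=\{\phi_u,\phi_w\}$ gives (4.3). Inserting (4.3) in (4.5) gives (4.4). ∎

Let $\Pi=\Pi(x)=1_{[0,n+1]}(Q)$. For a unitary basis $(u_j)$ of $T_x^{1,0}M$, put $a_j=Y_{u_j}$.

**Lemma 4.2.** *Uniformly in $x$ and in bounded $u$,*
$$(1+Q)a_j\Pi=O(\varepsilon),\qquad(Q-n)\Pi=O(\varepsilon),\qquad\Pi Y_u\Pi=O(\varepsilon),\tag{4.7}$$
$$\|\Pi^\perp v\|\le C\sum_j\|a_jv\|+C\varepsilon\|v\|_1.\tag{4.8}$$

*Proof.* Let $\nu$ run over an orthonormal basis of the normal space. Then
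$$Q=n+2\sum_ja_j^*a_j+\Lambda,\qquad\Lambda=\sum_j([a_j,a_j^*]-1)+\sum_\nu Y_\nu^2.$$
Lemma 4.1 gives $(1+Q)^{-1}\Lambda=O_1(\varepsilon)$. Compressing by $\Pi$ shows that $Q\ge n-C\varepsilon$. By (4.4),
$$(Q+2)a_j\Pi=a_j\Pi\,Q\Pi+O(\varepsilon).$$
Hence
$$\|a_j\Pi\|\le\frac{n+1}{n+2-C\varepsilon}\|a_j\Pi\|+C\varepsilon.$$
These two formulas prove the first estimate in (4.7). The second follows from the formula for $Q$. For the third, expand $Y_u$ in the $a_j$, $a_j^*$ and $Y_\nu$.

Finally, $\Gamma=(Q-n)^{-1}\Pi^\perp$ satisfies $\Gamma(1+Q)=O(1)$. The identity $\Pi^\perp=2\sum\Gamma a_j^*a_j+\Gamma\Lambda$ gives (4.8). ∎

The spectrum of $Q$ therefore lies in $[n-C\varepsilon,n+C\varepsilon]\cup[n+1,\infty)$. So
$$\Pi=\frac1{2\pi i}\oint_{|\lambda-n|=1/2}(\lambda-Q)^{-1}d\lambda$$
is smooth in $x$, and $E_x=\operatorname{Ran}\Pi(x)$ defines a bundle over $\Omega$. Define unitary connections on $\Omega\times H$ and on $E$ by
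$$\mathbb D_u=\partial_u-\frac i\varepsilon Y_{Ju},\qquad\nabla=\Pi\,\mathbb D.$$

**Proposition 4.3.** *We have $[\mathbb D_u,\Pi]=O(1)$, and $(E,\nabla)$ is almost prequantum.*

*Proof.* For tangent $u$, (4.4) gives
$$[\mathbb D_u,Q]=-\frac2\varepsilon Y_u+\frac i\varepsilon[Q,Y_{Ju}]=O_2(1).\tag{4.9}$$
The contour formula then gives the first claim.

Let $u,w$ be real commuting vector fields. Then $\partial_u(Y_{Jw})=Y_{\partial_u(Jw)}-\varepsilon^{-1}u\cdot Jw$. Thus the derivative terms in the curvature of $\mathbb D$ contribute the scalar $2i\hbar^{-1}u\cdot Jw$. By (4.3), the commutator term contributes $-i\hbar^{-1}u\cdot Jw$. Since $u\cdot Jw=-\omega(u,w)$,
$$R^{\mathbb D}(u,w)=-\frac i\hbar\omega(u,w)+\frac1\varepsilon Y_\sigma+O_2(1),\tag{4.10}$$
where $\sigma\in\mathbb C^m$ is bounded and independent of $k$. With $S_u=\Pi^\perp[\mathbb D_u,\Pi]\Pi$, the Gauss equation reads
$$R(u,w)=\Pi R^{\mathbb D}(u,w)\Pi+S_u^*S_w-S_w^*S_u.\tag{4.11}$$
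Now use $S_u=O(1)$ and $\Pi Y_\sigma\Pi=O(\varepsilon)$. ∎

## 5. The coherent state transform: proof of Theorem A(2)

By Theorem A(1) and Lemma 2.3, it suffices to realize $T|_{C_c^\infty(\Omega)}$ in $E$.

### Step 1. An exact isometry

On $L^2(\mathbb R^m_y;H)$ put $D=-i\varepsilon\partial_y$ and $\tilde Y=(X-y)/\varepsilon$. Let $\mathcal U=\exp(-iX\cdot D/\varepsilon)$. This is the unitary Fourier multiplier with symbol $e^{-G}$, where $G=it\cdot X/\varepsilon$ and $t$ is the value of $D$. Define an isometry $W:H\to L^2(\mathbb R^m;H)$ by
$$Wv=\mathcal U(\gamma v),\qquad\gamma(y)=(2/\pi\hbar)^{m/4}e^{-|y|^2/\hbar}.$$
If a $B(H)$-valued symbol $p(t)$ is polynomially bounded, uniformly in $k$, then $p(D)W=O(1)$. We write $r(t)$ for any symbol bounded by $C(1+|t|^2)$.

By (Q2),
$$[G,T(f)]=-\varepsilon\sum_bT(\{\phi_b,f\})t_b+O(\varepsilon^3|t|),\qquad[G,[G,T(f)]]=O(\hbar|t|^2).$$
For $0\le\theta\le1$, Taylor's formula gives
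$$e^{-\theta G}T(f)e^{\theta G}=T(f)+\theta\varepsilon\sum_bT(\{\phi_b,f\})t_b+\hbar\,r(t).\tag{5.1}$$
Since $WT(f)=\mathcal UT(f)\mathcal U^*W$, the case $\theta=1$ yields
$$WT(f)=T(f)W+\varepsilon\sum_bT(\{\phi_b,f\})D_bW+O(\hbar).\tag{5.2}$$

On the Fourier side $y/\varepsilon=i\partial_t$. Duhamel's formula gives
$$\mathcal U\,\frac{y_a}\varepsilon\,\mathcal U^*=\frac{y_a}\varepsilon-\frac1\varepsilon\int_0^1e^{-\theta G}X_ae^{\theta G}d\theta.$$
Put $\Theta_{ab}=T(\{\phi_a,\phi_b\})$. By (5.1),
$$Z:=\mathcal U\Big(iD+\frac{2y}\varepsilon\Big)\mathcal U^*=iD+\Theta D-2\tilde Y+\varepsilon r(D).\tag{5.3}$$
Since $iD+2y/\varepsilon$ kills $\gamma$, we have $ZW=0$. Conversely, $\mathcal U$ commutes with $D$. So Lemma 2.1 gives, for compactly supported $F\in H^1$,
$$\|F-WW^*F\|\le C\sum_a\|(1+|D|^2)^{-1/2}Z_aF\|.\tag{5.4}$$

The equation $ZW=0$ shows that $\tilde YW$ and $D\tilde YW$ are $O(1)$. Hence $\tilde YDW=O(1)$ as well.

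### Step 2. The equations near $\Omega$

Let $\mathcal N$ be the tube of points $y=x+z$, with $x\in\Omega$, $z$ normal at $x$, and $|z|<\delta$. Choose $\delta$ so small that a slightly larger tube is embedded and meets $\phi(M)$ only at $z=0$. Put $\zeta=z/\varepsilon$. On $\mathcal N$, the objects $Y$, $J$ and all vector fields are evaluated at the foot point $x$. Thus $Y=\tilde Y+\zeta$.

Multiply $ZW=0$ on the left by $\tilde Y$. On $\mathcal N$ the operators $\varepsilon\tilde Y$ and $[\tilde Y,\Theta]$ are $O(1)$. We obtain $\tilde Y\tilde YW=O(1)$ on $\mathcal N$.

For $F\in C_c^\infty(\mathbb R^m)$, the first-order Taylor formula and (Q1) give, uniformly in $y\in\mathbb R^m$,
$$\|(T(F\circ\phi)-F(y))v\|\le C\varepsilon\Big(\|v\|+\sum_a\|\tilde Y_av\|\Big).\tag{5.5}$$
Take $F=z_a$ on $\mathcal N$, cut off so that $F\circ\phi=0$. We get $|\zeta|\|v\|\le C(\|v\|+\sum\|\tilde Y_av\|)$ on $\mathcal N$. Apply this pointwise to $W$, $DW$, $\tilde YW$, and then $\zeta W$. It follows that $YW$, $YDW$ and $YYW$ are $O(1)$ on $\mathcal N$.

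By (4.2), $\Theta=J+O_1(\varepsilon)$. Put $Z^0=iD+JD-2\tilde Y$. Then $Z^0W=O(\varepsilon)$ on $\mathcal N$. The components of $Z^0$ are
$$u\cdot Z^0=\begin{cases}-2Y_u,&u\in T^{1,0}_xM,\\ 2(\varepsilon\partial_u-Y_u),&u\in T_x^{0,1}M,\\ \varepsilon\partial_u+2u\cdot\zeta-2Y_u,&u\text{ normal}.\end{cases}\tag{5.6}$$
On sections over $\Omega$, the middle expression is $2\varepsilon\mathbb D_u$.

### Step 3. Removing the normal variables

Let $\vartheta(z)$ be a radial cutoff, equal to $1$ near $0$ and supported in $|z|<\delta$. Define $\iota:L^2(\Omega;H)\to L^2(\mathbb R^m;H)$ by
$$\iota s(x+z)=(2/\pi\hbar)^{(m-2n)/4}e^{-|\zeta|^2}\vartheta(z)\,s(x)$$
on $\mathcal N$, and by zero elsewhere. Then $\iota^*\iota=1+O(\varepsilon)$, and $\iota$ commutes with operator-valued functions of $x$. Put
$$V_1=\iota^*W,\qquad V=\Pi V_1.$$

For a tangent vector field $u$ on $\Omega'$, let $\hat u$ be its lift to $\mathcal N$ orthogonal to the normal discs. Then $\hat u=u+O(|z|)$ and $\hat u|z|^2=0$. Hence $\partial_{\hat u}\iota=\iota\partial_u$. Taking formal adjoints gives $\partial_u\iota^*=\iota^*\partial_{\hat u}+O(1)$. Against the Gaussian, a factor $|z|$ contributes $O(\varepsilon)$. Therefore
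$$\iota^*\partial_uW=\partial_uV_1+O(1),\qquad\|\partial_u\iota s-\iota\partial_us\|\le C(\|s\|+\|\varepsilon\,ds\|).\tag{5.7}$$

Apply $\iota^*$ to the first line of (5.6) and use (4.8). This gives
$$V=V_1+O(\varepsilon).\tag{5.8}$$
The last line of (5.6) and (4.2) give $(\varepsilon\partial_\nu+2\nu\cdot\zeta)\vartheta W=O(\varepsilon)$ for normal $\nu$. Apply Lemma 2.1 on each normal space. For unit $v$, it gives $\vartheta Wv=\iota s+O(\varepsilon)$ on $\mathcal N$ for some $s=O(1)$. Applying $\iota^*$ shows $s=V_1v+O(\varepsilon)$. So
$$\vartheta W=\iota V_1+O(\varepsilon)\quad\text{on }\mathcal N.\tag{5.9}$$

### Step 4. $V$ is a realization

*(R1).* Proposition 4.3 gives $\nabla_uV=\Pi\mathbb D_uV_1+O(1)$. For $u$ of type $(0,1)$, the middle line of (5.6) and (5.7) give $\mathbb D_uV_1=O(1)$.

*(R3).* For $f\in C_c^\infty(\Omega)$ put $F=f(x)\vartheta(z)$, so that $F\circ\phi=f$. By (5.2), (5.5) and (5.9),
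$$WT(f)=FW+O(\varepsilon)=\iota fV_1+O(\varepsilon).$$
Apply $W^*$ and use (5.8).

*(R4).* The functions $\{\phi_b,f\}$ are the components of $\xi_f$. Insert (4.2) in (5.2), apply $\iota^*$, and use (5.7):
$$V_1T(f)=\big(f+\varepsilon Y_{\operatorname{grad}f}-i\hbar\partial_{\xi_f}\big)V_1+O(\hbar)=(f-i\hbar\mathbb D_{\xi_f})V_1+O(\hbar).$$
Hence $VT(f)-fV=-i\hbar\nabla_{\xi_f}V+O(\hbar)$. Pair this with a test section $s$. The $(0,1)$ part of $\xi_f$ is controlled by (R1). Integrating the $(1,0)$ part by parts produces $\bar\partial s$ and a bounded term. This proves (R4).

*(R2).* Let $s$ be a test section of $E$ with $\|s\|_*=1$. By (2.2), $\varepsilon\nabla s=O(1)$. Moreover,
$$\varepsilon\partial_us=\varepsilon\nabla_us+\varepsilon[\mathbb D_u,\Pi]s+iY_{Ju}s.$$
Both $s$ and $\nabla_us$ take values in $\operatorname{Ran}\Pi$. So (4.1) and $\varepsilon Y=O(1)$ show that $\varepsilon\,ds$ and $Y\varepsilon\,ds$ are $O(1)$. Consequently $D\iota s$ and $YD\iota s$ are $O(1)$, and $(\Theta-J)D\iota s=O(\varepsilon)$.

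Each line of (5.6), applied to $\iota s$, is $O(\varepsilon)$. For the first line use (4.7). For the second use (5.7), Proposition 4.3 and $\|\bar\partial s\|\le1$. For the third use the Gaussian form of $\iota$ and (4.2).

Finally, $(1+|D|^2)^{-1/2}r(D)\iota s=O(1)$. Thus (5.3) and (5.4) give $\iota s=WV_1^*s+O(\varepsilon)$. Applying $\Pi\iota^*$ yields $s=VV^*s+O(\varepsilon)$. ∎

## 6. The bundle is an invariant: proof of Theorem A(3)

Boundedly isomorphic bundles give equivalent families by Lemma 2.3.

Conversely, suppose $T^E$ and $T^{E'}$ are equivalent. We may use the projectors $P,P'$ of Section 3. Fix $\Omega\Subset M$ and a compact neighbourhood $K$ of $\overline\Omega$. Extend the corresponding $U$ by zero to $L^2(M,E)$. By (3.4) and (3.5),
$$\mathcal K'_fU=U\mathcal K_f+O(\hbar)\qquad(\operatorname{supp}f\subset K).\tag{6.1}$$

For $x\in\Omega$ define the peak sections $e_x:E_x\to L^2(M,E)$ by
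$$(e_xw)(y)=(2\pi\hbar)^{-n/2}e^{-d^2/4\hbar}\,\vartheta(d)\,\tau(y,x)w,\qquad d=d(x,y).$$
Here $\tau$ is parallel transport along the short geodesic, and $\vartheta$ is a cutoff of small fixed radius. Then $e_x^*e_x=1+O(\varepsilon)$. Define $e'_x$ likewise and put
$$\Phi(x)=e_x'^*Ue_x.$$

**The derivative of $\Phi$ is bounded.** Let $f$ be real and supported in $K$, and put $\xi=\xi_f$. Let $c:[0,1]\to M$ be the geodesic from $x$ to $y$. Let $\mathcal J$ be the Jacobi field with end values $\xi(x),\xi(y)$. The variation of parallel transport is
$$(\nabla^x_\xi+\nabla^y_\xi)\tau(y,x)=\int_0^1\tau(y,c(t))\,R(\dot c,\mathcal J)\,\tau(c(t),x)\,dt.$$
Since $\mathcal J=\xi+O(d)$ and $\omega(\dot c,\xi)=df(\dot c)$, this equals $-\frac i\hbar(f(y)-f(x))\tau+O(1+d^2/\hbar)$. Also $(\xi^x+\xi^y)d^2=O(d^2)$. Hence
$$\nabla^x_\xi e_x=-\frac i\hbar(\mathcal K_f-f(x))e_x+O(1).$$
By (6.1),
$$\nabla_\xi\Phi=\frac i\hbar e_x'^*(\mathcal K_f'U-U\mathcal K_f)e_x+O(1)=O(1).$$
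Finitely many such $\xi$ span the tangent bundle over $\overline\Omega$.

**$\Phi$ is nearly unitary.** Use geodesic coordinates $z\in\mathbb C^n\cong(T_xM,J)$, and trivialize by $\tau(\cdot,x)$. Cut the coordinates off outside $\operatorname{supp}\vartheta$. In this gauge the connection form is
$$-\frac1{4\hbar}\sum_j(\bar z_j\,dz_j-z_j\,d\bar z_j)+O(|z|^2/\hbar+|z|).$$
Put $\zeta=z/\varepsilon$ and $\mu=(1+|\zeta|^2)^{1/2}$. We have $\xi_{\bar z_j}=2i\partial_{z_j}+O(|z|)$. It follows that
$$\varepsilon\bar\partial s(\partial_{\bar z_j})\simeq(\partial_{\bar\zeta_j}+\zeta_j/4)s,\qquad\frac1{2\varepsilon}\mathcal K_{\bar z_j}s\simeq(\partial_{\zeta_j}+\bar\zeta_j/4)s,\tag{6.2}$$
with pointwise errors at most $C\varepsilon\mu(\mu|s|+|\varepsilon\nabla s|)$. In particular $\bar\partial e_x=O(1)$ and $\mathcal K_{\bar z_j}e_x=O(\hbar)$.

Let $|w|=1$ and $s=Ue_xw$. Since $e_x=P\vartheta Pe_x+O(\varepsilon)$, we have $\|s\|=1+O(\varepsilon)$. Since $s\in\operatorname{Ran}P'$, both $\bar\partial(\vartheta s)$ and $\varepsilon\nabla(\vartheta s)$ are $O(1)$. Applying (6.1) to $f=\vartheta$ and $f=\bar z_j$ gives
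$$\vartheta s=s+O(\varepsilon),\qquad\mathcal K'_{\bar z_j}(\vartheta s)=O(\hbar).$$
The second estimate implies $\mu\vartheta s=O(1)$.

Now apply Lemma 2.1, with weight $\mu$, to $\vartheta s$. By (6.2), $s$ lies within $O(\varepsilon)$ of $\operatorname{Ran}e'_x$. Hence $|\Phi w|=1+O(\varepsilon)$. The same argument applies to $U^*$ and $\Phi^*$, and all estimates are uniform in $x$. So $\Phi(\Phi^*\Phi)^{-1/2}$ is a unitary isomorphism with bounded derivative.

**Bounded rank.** Suppose the ranks are bounded and the bundles are topologically isomorphic over relatively compact sets. Cover $\overline\Omega$ by finitely many small convex balls $B_i$. Write $\omega=d\lambda_i$ on $B_i$, and $\lambda_i-\lambda_j=df_{ij}$ on $B_i\cap B_j$.

The connection $\nabla+i\lambda_i/\hbar$ has bounded curvature. In its radial frame, $\nabla=d-i\lambda_i/\hbar+A_i$ with $A_i=O(1)$. The transition functions are $e^{if_{ij}/\hbar}g_{ij}$, where
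$$dg_{ij}=g_{ij}A_j-A_ig_{ij}=O(1).$$
The same holds for $E'$, with the same scalar phases.

Let $\ell_k$ be the infimum of $\sup_\Omega\|\nabla\Phi\|$ over unitary isomorphisms. Suppose $\ell_k\to\infty$ along a subsequence. By Arzelà–Ascoli we may assume that the rank is constant and that $g_{ij},g'_{ij}$ converge uniformly.

Fix a large index $k_0$ in this subsequence and a smooth unitary isomorphism $E_{k_0}\to E'_{k_0}$ near $\bigcup\overline{B_i}$. The phases cancel, so its local matrices satisfy $\Phi_ig_{ij}=g'_{ij}\Phi_j$ at $k_0$. For later $k$, the same matrices define local unitary maps $E_k\to E'_k$. These maps have uniformly bounded covariant derivatives and differ by less than $1/2$ on overlaps. Patch them with a fixed partition of unity and take the unitary part. This bounds $\ell_k$, a contradiction. ∎

## 7. Proofs of Theorem B and Corollary D

**Theorem B(1).** Since $E_x\subset H$, infinite rank forces infinite dimension. For finite rank, $\dim H=\operatorname{rank}P$ with $P$ as in Section 3. By (3.3), the spectrum of $\Box$ lies in $[0,C\varepsilon]\cup[1,\infty)$.

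Let $D^c$ be the spin$^c$ Dirac operator on $\Lambda^{0,\bullet}\otimes E$, and let $\mathsf N$ be the form degree. The Lichnerowicz formula [MM, §1.3] gives
$$(D^c)^2=(\nabla^{\rm Cl})^*\nabla^{\rm Cl}+(2\mathsf N-n)/\hbar+O(1).$$
Give $\Lambda^{0,\bullet}$ a fixed degree-preserving unitary connection that is trivial in degree zero. It differs from the Clifford connection by a bounded one-form. By (2.1), applied to $\Lambda^{0,\bullet}\otimes E$,
$$\hbar\|D^cs\|^2=q(s)+O(\varepsilon)\big(q(s)+\|s\|^2\big),\qquad q(s)=\langle(\Box+2\mathsf N)s,s\rangle.$$

By min–max, $\hbar(D^c)^2$ has exactly $\operatorname{rank}P$ eigenvalues below $1/2$ on even forms, and none on odd forms. The difference of these two counts is the index. By the Atiyah–Singer theorem it equals $\int\operatorname{ch}(E)\operatorname{Td}(M)$. The asymptotic formula follows from Chern–Weil theory.

**Theorem B(2).** For an almost prequantum line bundle, $c_1(E)-[\omega]/2\pi\hbar=[i\beta/2\pi]$ is bounded. Conversely, given $c_k$, choose a line bundle with this Chern class and a connection for which $\beta$ is harmonic. Then $\beta=O(1)$. Apply Theorem A.

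**Theorem B(3).** By part (1), the rank is bounded. The bundles $F_k=E_k\otimes L^{-k}$ have bounded curvature. As in Section 6, their transition functions in radial frames form a precompact set. Uniformly close cocycles define isomorphic bundles, so only finitely many types occur. Fix a connection on each type and apply Theorem A(3). ∎

**Corollary D.** (1) By Theorem B(1), the multiplicity is bounded and is determined by $\dim H_k$ for large $k$. Riemann–Roch then determines the degree. Rank and degree classify bundles on a closed surface.

(2) Let $\alpha$ generate $H^2(M;\mathbb Z)$, with $[\omega]$ a positive multiple of $\alpha$. The polynomial $d\mapsto\int e^{d\alpha}\operatorname{Td}(M)$ is strictly increasing for large $d$. So $\dim H_k$ determines $c_k$.

(3) On $S^2\times S^2$, take the standard Berezin–Toeplitz quantizations of $\mathcal O(k+1,k)$ and $\mathcal O(k,k+1)$. Both have dimension $(k+1)(k+2)$, but the bundles are not isomorphic. On $S^2$, take $\mathcal O(k-1)^{\oplus(k+1)}$ and $\mathcal O(k)^{\oplus k}$. Both give dimension $k(k+1)$, but the ranks differ. All four examples satisfy the stronger axioms of [IKP], by [BMS, MM].

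(4) The form $\omega$ is exact, so an almost prequantum line bundle exists. Also, $M$ is exhausted by relatively compact domains on which every line bundle is trivial. Apply Theorem A. ∎

## 8. Proof of Theorem C

We use the notation of Section 4. Fix $x\in\Omega$ and $u,w\in T_xM$. We show that, under (Q3), $\beta_x(u,w)$ converges as $k\to\infty$.

Write $B\approx B'$ if $(1+Q)^{-1}(B-B')(1+Q)^{-1}\to0$. Call $B$ *quadratic* if $B\approx p(Y)$, where $p$ is a noncommutative polynomial of degree at most two, independent of $k$.

**The remainders are quadratic.** Applying (Q3) to (4.6) gives
$$T(f)=f(x)+\varepsilon Y_{\operatorname{grad}f}+\hbar\Big(\sum T(f_{ab})Y_aY_b+T(h)+o(1)\Big)$$
for a fixed $h\in\mathcal A$. By (4.2), the bracket is quadratic. In particular $Y_\nu/\varepsilon$ is quadratic for normal $\nu$.

By (Q3) again, the $O_2(\hbar)$ term in (4.3) is $\hbar$ times a quadratic operator. So the $O_2(1)$ term in (4.10) is quadratic. Insert (4.3) in
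$$[Q,Y_u]=\sum_a\big(Y_a[Y_a,Y_u]+[Y_a,Y_u]Y_a\big).$$
This shows that $\varepsilon^{-1}([Q,Y_u]-2iY_{Ju})$ is quadratic. By (4.9), so is $[\mathbb D_u,Q]$.

**Wick calculus.** Let $B$ be quadratic. Express its polynomial in the $a_j$, $a_j^*$ and $Y_\nu$. Using (4.3), move the $a_j$ and $Y_\nu$ to the right. Since $a_j\Pi$ and $Y_\nu\Pi$ are $O(\varepsilon)$,
$$B\Pi\approx(p_0+p_1+p_2)\Pi,$$
where $p_l$ is a fixed homogeneous polynomial of degree $l$ in the $a_j^*$. By (4.4), its adjoint and (4.7), we have $(Q-n-2l)p_l\Pi\approx0$. Since $\Pi a_j^*=O(\varepsilon)$, we conclude that
$$\Pi B\Pi=p_0\Pi+o(1),\qquad\Gamma B\Pi=\big(\tfrac12p_1+\tfrac14p_2\big)\Pi+o(1).\tag{8.1}$$

**The terms of (4.11) converge.** The quadratic term of (4.10) is covered by (8.1). So is the normal part of $\varepsilon^{-1}\Pi Y_\sigma\Pi$. For the tangent part, (4.7) gives
$$\Pi[Q,Y_u]\Pi=[(Q-n)\Pi,\ \Pi Y_u\Pi]=O(\hbar).$$
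Thus $\varepsilon^{-1}\Pi Y_{Ju}\Pi$ is, up to $o(1)$, the compression of a quadratic operator. It converges by (8.1).

Differentiating $[Q,\Pi]=0$ gives $QS_u-S_uQ=-\Pi^\perp[\mathbb D_u,Q]\Pi$. By (4.7) and (8.1),
$$S_u=-\Gamma[\mathbb D_u,Q]\Pi+O(\varepsilon)=q_u(a^*)\Pi+o(1)$$
for a fixed polynomial $q_u$ of degree at most two. For any such polynomial $q$, (4.3) and (4.7) give
$$(1+Q)^{-1/2}\big(a_jq(a^*)-(\partial_jq)(a^*)\big)\Pi\to0.$$
Since $\Pi a_i(1+Q)^{1/2}=O(1)$, this reduces $S_u^*S_w$ to the compression of a quadratic operator. It converges by (8.1).

**Conclusion.** The forms $\beta$ are uniformly bounded and converge pointwise. Let $\Sigma$ be a smooth integral $2$-cycle, and choose $\Omega$ containing it. Put $n_k=\langle c_1(E_k),\Sigma\rangle\in\mathbb Z$ and $\rho=\int_\Sigma\omega/2\pi$. By dominated convergence,
$$n_k-k\rho=\frac i{2\pi}\int_\Sigma\beta$$
converges. Hence $n_{k+1}-n_k\to\rho$. It follows that $\rho\in\mathbb Z$ and that $n_k-k\rho$ is eventually constant.

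If $M$ is closed, $H_2(M;\mathbb Z)$ is finitely generated. So $c_1(E_k)-kc_1(L)$ is eventually constant modulo torsion, and Theorem A(3) completes the proof. ∎

## References

[An] R. F. V. Anderson, *The Weyl functional calculus*, J. Funct. Anal. 4 (1969).

[BG] L. Boutet de Monvel, V. Guillemin, *The Spectral Theory of Toeplitz Operators*, Ann. of Math. Studies 99, 1981.

[BMS] M. Bordemann, E. Meinrenken, M. Schlichenmaier, *Toeplitz quantization of Kähler manifolds and $gl(N)$, $N\to\infty$ limits*, Comm. Math. Phys. 165 (1994).

[Ch] L. Charles, *Semi-classical properties of geometric quantization with metaplectic correction*, Comm. Math. Phys. 270 (2007).

[Fe] B. Fedosov, *Deformation Quantization and Index Theory*, Akademie Verlag, 1996.

[Ha] E. Hawkins, *An obstruction to quantization of the sphere*, arXiv:0706.2946.

[HM] C.-Y. Hsiao, G. Marinescu, *Berezin–Toeplitz quantization for lower energy forms*, Comm. Partial Differential Equations 42 (2017).

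[IKP] L. Ioos, D. Kazhdan, L. Polterovich, *Almost representations of algebras and quantization*, arXiv:2005.11693.

[ILMM] L. Ioos, W. Lu, X. Ma, G. Marinescu, *Berezin–Toeplitz quantization of non-compact manifolds*, arXiv:2605.19079.

[IMM] G. Ishiki, T. Matsumoto, H. Muraki, *Information metric, Berry connection and Berezin–Toeplitz quantization for matrix geometry*, arXiv:1804.00900.

[Is] G. Ishiki, *Matrix geometry and coherent states*, Phys. Rev. D 92 (2015).

[MM] X. Ma, G. Marinescu, *Holomorphic Morse Inequalities and Bergman Kernels*, Progr. Math. 254, Birkhäuser, 2007.

[St] H. Steinacker, *Quantum (matrix) geometry and quasi-coherent states*, arXiv:2009.03400.
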